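\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\g}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bfx}{\mathbf x}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title{Bounds for the Chevalley map of $\gl_n$ that are uniform in the rank, the field and the test function}
\author{Claude}
\date{Autonomous unpublished manuscript}

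\begin{abstract}
Let $F$ be a non-Archimedean local field of any characteristic. We bound the $L^r$ norm, for $r<\infty$, of the push forward of a smooth measure under the Chevalley map of $\gl_n(F)$. The bound is optimal in the level of the measure, and its constant does not depend on $n$, on $F$, or on the support. We prove a similar bound on each Cartan double coset of $\GL_n(F)$, where the constant involves the $q$-dimension of the corresponding representation of the dual group.

It follows that the characteristic polynomial of a random integral matrix and a random monic polynomial are contiguous as $n\to\infty$. It also follows that the Chevalley map is flat on jets in every characteristic, even after a twist by a cocharacter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $F$ be a non-Archimedean local field with ring of integers $O$, uniformizer $\varpi$ and residue field of size $q$. Put $\g=\gl_n(F)$. Let $\fc\cong F^n$ be the space of monic polynomials $\bfx^n+a_1\bfx^{n-1}+\dots+a_n$, with the Haar measure for which $\vol(O^n)=1$. The Chevalley map $p=(p_1,\dots,p_n):\g\to\fc$ sends a matrix to its characteristic polynomial. We write $\|p_*\nu\|_r$ for the $L^r$ norm of the density of $p_*\nu$.

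Aizenbud, Avni, Gourevitch, Kazhdan and Sayag \cite{AAGKS} showed that, for $F=\F_\ell((t))$, this norm is finite whenever $\nu$ is smooth and compactly supported and $r<\infty$. We determine how large it can be.

For $\lambda=(\lambda_1\le\dots\le\lambda_n)\in\Z^n$ let $\varpi^\lambda=\operatorname{diag}(\varpi^{\lambda_i})$, and set
$$
\g_\lambda=\varpi^\lambda\gl_n(O),\qquad
\fc_\lambda=\{a\in\fc: a_i\in\varpi^{\lambda_1+\dots+\lambda_i}O\text{ for all }i\}.
$$
Since $\pm p_i$ is a sum of $i\times i$ minors, $p(\g_\lambda)\subset\fc_\lambda$. Let $k(\lambda)$ be the number of distinct entries of $\lambda$. For $0<z<1$ put
$$
d_\lambda(z)=\prod_{i<j}\frac{1-z^{\lambda_j-\lambda_i+j-i}}{1-z^{j-i}},\qquad
P(z)=\prod_{i\ge1}\frac1{1-z^i}.
$$
Thus $d_\lambda$ is the $q$-analog, in the variable $z$, of the dimension of the irreducible representation of $\GL_n(\mathbb C)$ with extremal weight $\lambda$. Finally, let
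$$
C(\lambda,r)=d_\lambda(q^{-1/r})\,P(q^{-1/r}),\qquad \eta=P(q^{-1})^{-1}>\tfrac14 .
$$

\begin{introtheorem}[\S\ref{sec:main}]\label{thm:A}
Let $A_0\in\g$ be arbitrary, let $\nu$ be the uniform probability measure on $A_0+\g_\lambda$, and let $1\le r<\infty$.
\begin{enumerate}
\item We have $\|p_*\nu\|_r\le C(\lambda,r)\,\vol(\fc_\lambda)^{\frac1r-1}$.
\item The constant satisfies
$$
\log C(\lambda,r)\le \frac{\pi^2r}{6\log q}+(k(\lambda)-1)\frac{\zeta(3)\,r^2}{(\log q)^2}.
$$
\item If $A_0=0$, then the density of $p_*\nu$ is at least $\eta^{k(\lambda)}\vol(\fc_\lambda)^{-1}$ almost everywhere on $\fc_\lambda$.
\end{enumerate}
\end{introtheorem}

The bound in (2) involves neither $n$, nor $A_0$, nor the size of the entries of $\lambda$. It is largest for $q=2$, so it is uniform in $F$. For $A_0=0$, H\"older's inequality gives $\|p_*\nu\|_r\ge\vol(\fc_\lambda)^{\frac1r-1}$, so (1) is sharp up to this constant.

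The theorem controls every test function. Let $K=K_0=\GL_n(O)$, and let $K_m=1+\varpi^m\gl_n(O)$ for $m\ge1$. The density of $p_*(\phi\,dg)$ is the regular semisimple orbital integral of $\phi$ with respect to the Gelfand--Leray measure.

\begin{introcorollary}\label{cor:B}
Let $1\le r<\infty$ and $s=1-\frac1r$.
\begin{enumerate}
\item If $\phi\in C_c^\infty(\g)$ is invariant under $\varpi^m\gl_n(O)$, where $m\in\Z$, then
$$
\|p_*(\phi\,dA)\|_r\le e^{\frac{\pi^2r}{6\log q}}\;q^{\,sm\frac{n(n+1)}2}\int|\phi|\,dA .
$$
\item If $\phi\in C_c^\infty(\GL_n(F))$ is supported in $K\varpi^\lambda K$ and is right $K_m$-invariant, where $m\ge0$, then
$$
\|p_*(\phi\,dg)\|_r\le 4\,C(\lambda,r)\;q^{\,sm\frac{n(n+1)}2}\vol(\fc_\lambda)^{-s}\int|\phi|\,dg .
$$
\end{enumerate}
\end{introcorollary}

Uniformity in $n$ allows us to compare random matrices with random polynomials.

\begin{introcorollary}\label{cor:C}
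Let $A$ be uniform in $\gl_n(O)$, and let $S\subset O^n\subset\fc$ be a Borel set of measure $\delta>0$. Then
$$
\tfrac14\,\delta\le\Prob(p(A)\in S)\le\delta\,\exp\Big(\pi\sqrt{\tfrac23\log_q(1/\delta)}\Big).
$$
In particular, along any sequence of ranks, fields and sets, $\Prob(p(A)\in S)\to0$ if and only if $\vol(S)\to0$.
\end{introcorollary}

Uniformity in $F$ has a geometric consequence. The expressions $t^{-(\lambda_1+\dots+\lambda_i)}p_i(t^\lambda X)$ are polynomials in the entries of $X$ with coefficients in $\Z[t]$. Evaluating them on matrices modulo $t^m$ gives a morphism $p_{\lambda,m}:\mathbb A^{n^2m}\to\mathbb A^{nm}$ over $\Z$. For $\lambda=0$ this is the Chevalley map on jets.

\begin{introcorollary}\label{cor:D}
For all $\lambda$ and all $m\ge1$, the morphism $p_{\lambda,m}$ is flat over every field.
\end{introcorollary}

\subsection{Background}

In characteristic zero, Harish-Chandra \cite{HC} proved that the normalized orbital integrals of a fixed test function are bounded. He used this to prove local integrability of cuspidal characters. For $\GL_n(\F_\ell((t)))$, the paper \cite{AGKS2} shows that $L^r$ bounds for all finite $r$ suffice for this purpose, and \cite{AAGKS} supplies those bounds. See \cite{Tsa} for a different approach to local integrability.

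These results treat one group, one field and one test function at a time. The closest uniform results that we know are the following.
\begin{itemize}
\item Yun \cite{Yun} gives pointwise bounds for the orbital integrals of the characteristic function of $\gl_n(O)$. His bounds contain a factor for each irreducible factor of the characteristic polynomial.
\item Shin and Templier \cite{ST}, with an appendix by Cluckers, Gordon and Halupczok, bound the normalized orbital integrals of the characteristic function of $K\varpi^\lambda K$ by $q^{a+b\|\lambda\|}$, for general unramified groups in large residue characteristic. The constants $a,b$ depend on the group.
\end{itemize}
Our bounds are in $L^r$ rather than pointwise. This is necessary for uniformity in $n$, as Proposition \ref{prop:sharp} shows.

For $\lambda=0$, Corollary \ref{cor:D} is due to Eisenbud and Frenkel \cite[Appendix]{Mus} in characteristic zero. For characteristic greater than $n$ see \cite{BKV}. In arbitrary characteristic, \cite[Theorem B]{AGKS1} gives the expected fiber dimension up to an additive constant.

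\subsection{Idea of the proof}

There are three steps.

\textbf{Step 1: Reduction to a Krylov determinant.}
The map $p$ is affine in one row of the matrix, and its linear part has determinant $\pm\,b\wedge Ab\wedge\dots\wedge A^{n-2}b$, where $b$ and $A$ are the blocks formed by the other rows. Minkowski's inequality bounds $\|p_*\nu\|_r$ by a negative moment of this determinant. This step is taken from \cite{AAGKS}.

\textbf{Step 2: A recursion on pairs of lattices.}
We view $\g_\lambda$ as $\Hom(\Lambda,L)$ for two lattices, and divide successively by the vectors $b,Ab,\dots$. This is a probabilistic form of the flag construction in \cite{AAGKS}, analogous to the tridiagonal models of \cite{DE}. The relative positions of the quotient lattices interlace, as do the singular numbers of corners of $p$-adic matrices studied in \cite{VP}. They therefore form a Gelfand--Tsetlin pattern.

\textbf{Step 3: Summation over patterns.}
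A pattern that allows the determinant to be $q^{-N}$ times its generic size has probability at most $q^{-N}$. The translation by $A_0$ is handled by enlarging one of the lattices at each step. The sum over patterns is a principal specialization of a Schur polynomial, which produces $d_\lambda$.

\subsection{Outlook}

Our results sharpen the measure-theoretic theorem of \cite{AAGKS}, and they fall short of the larger problems behind that paper. We do not prove local integrability for any new class of characters, and we do not treat groups other than $\GL_n$. Nor do we provide a general theory of integrals with parameters over $\F_\ell((t))$. The appearance of the dual group in $C(\lambda,r)$ suggests a form of Theorem \ref{thm:A} for other split groups, but Step 1 is special to $\gl_n$.

\subsection{Structure of the paper}

Notation is collected in \S\ref{sec:conv}. Step 1 is carried out in \S\ref{sec:red}, and Steps 2 and 3 in \S\ref{sec:moment}. The results stated above are deduced in \S\ref{sec:main}. In \S\ref{sec:sharp} we examine the dependence on $r$.

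\section{Conventions}\label{sec:conv}

\begin{itemize}
\item $v$ is the valuation of $F$, with $v(\varpi)=1$, and $|y|=q^{-v(y)}$.
\item A random element of a coset of a lattice is \emph{uniform} if its law is the normalized Haar measure. An affine map sends a uniform element to a uniform element of the image coset.
\item Let $\Lambda$ be a lattice in an $F$-vector space $V$ of dimension $m$. For $\omega\in\bigwedge^iV$ put $v_\Lambda(\omega)=\sup\{j:\omega\in\varpi^j\bigwedge^i\Lambda\}$.
\item A pair of lattices $(\Lambda,L)$ has \emph{type} $\mu=(\mu_1\le\dots\le\mu_m)$ if $\Lambda$ has a basis $e_1,\dots,e_m$ such that the vectors $\varpi^{\mu_i}e_i$ form a basis of $L$. We call such a basis \emph{adapted}. Every pair has a unique type.
\item $\Hom(\Lambda,L)=\{A\in\End(V):A\Lambda\subset L\}$.
\item $|\mu|=\sum_i\mu_i$ and $w(\mu)=\sum_i(m-i)\mu_i$.
\item For $\sigma\in\Z^{m-1}$ we write $\sigma\prec\mu$ if $\mu_i\le\sigma_i\le\mu_{i+1}$ for all $i$.
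\item For $A\in\End(V)$ and $b\in V$ let $\kappa(A,b)=b\wedge Ab\wedge\dots\wedge A^{m-1}b$. Given a pair $(\Lambda,L)$ of type $\mu$, the \emph{excess} of $(A,b)$ is
$$
e(A,b)=v_L(\kappa(A,b))-w(\mu).
$$
For $m=0$ we have $\kappa=1$ and $e=0$.
\end{itemize}

\section{Reduction to the Krylov determinant}\label{sec:red}

This section restates the argument of \cite[\S\S3--4]{AAGKS} with explicit constants. Write a uniform element of $A_0+\g_\lambda$ in block form as
$$
X=\begin{pmatrix}a&c\\ b&A\end{pmatrix},\qquad a\in F .
$$
Put $m=n-1$, $\mu=(\lambda_2,\dots,\lambda_n)$, $\Lambda=O^m$ and $L=\varpi^\mu\Lambda$. Then $(A,b)$ is uniform in a coset of $\Hom(\Lambda,L)\times L$. The row $(a,c)$ is independent of $(A,b)$, and is uniform in a coset of $\varpi^{\lambda_1}O^n$.

\begin{lemma}\label{lem:row}
Fix $(A,b)$ with $\kappa(A,b)\ne0$. Then $p(X)$ is uniform in a coset of a lattice in $\fc$ of volume $q^{-e(A,b)}\vol(\fc_\lambda)$.
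\end{lemma}

\begin{proof}
Let $\chi$ be the characteristic polynomial of $A$. Then
$$
p(X)=(\bfx-a)\chi(\bfx)-c\,\adj(\bfx I-A)\,b .
$$
From $(\bfx I-A)\adj(\bfx I-A)=\chi(\bfx)I$ we get $\adj(\bfx I-A)=\sum_{j=0}^{m-1}\bfx^{m-1-j}Q_j(A)$, where $Q_j$ is a monic polynomial of degree $j$. Hence $p(X)$ is affine in $(a,c)$, and its linear part has determinant
$$
\pm\det(Q_0(A)b,\dots,Q_{m-1}(A)b)=\pm\det(b,Ab,\dots,A^{m-1}b).
$$
The valuation of this determinant is $v_\Lambda(\kappa(A,b))=e(A,b)+w(\mu)+|\mu|$. It remains to note that
$$
n\lambda_1+w(\mu)+|\mu|=\sum_{i=1}^n(n+1-i)\lambda_i=-\log_q\vol(\fc_\lambda).\qedhere
$$
\end{proof}

\section{Negative moments of the Krylov determinant}\label{sec:moment}

The following estimate is the core of the paper.

\begin{theorem}\label{thm:moment}
Let $(\Lambda,L)$ be a pair of lattices of type $\mu$ in a space $V$ of dimension $m$. Let $(A,b)$ be uniform in an arbitrary coset of $\Hom(\Lambda,L)\times L$. Let $0<s<1$ and $z=q^{s-1}$. Then
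$$
\E\,q^{s\,e(A,b)}\le d_\mu(z)\prod_{i=1}^m\frac1{1-z^i}.
$$
In particular, $\kappa(A,b)\neq0$ almost surely.
\end{theorem}

\begin{proof}[Idea of the proof]
Dividing by $Fb$ gives the same problem in dimension $m-1$. The change of type is measured by integers $T_1\ge\dots\ge T_m$. Their positive parts add at most $\sum T_i^+$ to the excess. They also force divisibility conditions on the coordinates of $b$, which hold with probability at most $q^{-\sum T_i^+}$. The resulting recursion is the branching rule for Schur polynomials.
\end{proof}

We begin with that rule.

\begin{lemma}\label{lem:branch}
For $m\ge1$ we have
$$
d_\mu(z)=\sum_{\sigma\prec\mu}z^{\sum_{i<m}i(\mu_{i+1}-\sigma_i)}\,d_\sigma(z).
$$
\end{lemma}

\begin{proof}
Both sides are unchanged when a constant is added to all entries of $\mu$, so assume $\mu_1\ge0$. Let $s_\mu$ be the Schur polynomial of the partition $(\mu_m,\dots,\mu_1)$. By \cite[I.3, Example 1, and I.5]{Mac},
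$$
s_\mu(1,z,\dots,z^{m-1})=z^{w(\mu)}d_\mu(z),\qquad
s_\mu(y_1,\dots,y_m)=\sum_{\sigma\prec\mu}s_\sigma(y_1,\dots,y_{m-1})\,y_m^{|\mu|-|\sigma|}.
$$
Substitute $y_i=z^{i-1}$ and use
$$
(m-1)(|\mu|-|\sigma|)+w(\sigma)-w(\mu)=\sum_{i<m}i(\mu_{i+1}-\sigma_i).\qedhere
$$
\end{proof}

In the next two lemmas we fix $b\ne0$ and denote images in $\bar V=V/Fb$ by a bar. For any lattice $M\subset V$ and any $\omega\in\bigwedge^iV$ we have
\begin{equation}\label{eq:wedge}
v_M(b\wedge\omega)=v_M(b)+v_{\bar M}(\bar\omega),
\end{equation}
as one sees in a basis of $M$ whose first vector is proportional to $b$.

Fix a basis $e_1,\dots,e_m$ adapted to $(\Lambda,L)$, and write $b=\sum_i y_i\varpi^{\mu_i}e_i$. Let $\beta=v_\Lambda(b)$, let $\bar\mu$ be the type of $(\bar\Lambda,\bar L)$, and put
$$
T_i=\beta+\sum_{l<i}\bar\mu_l-\sum_{l\le i}\mu_l\qquad(1\le i\le m).
$$

\begin{lemma}\label{lem:type}
The following hold.
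\begin{enumerate}
\item $\bar\mu\prec\mu$. Hence $T_i-T_{i+1}=\mu_{i+1}-\bar\mu_i\ge0$.
\item $T_1=\beta-\mu_1$ and $T_m=v_L(b)$.
\item $v(y_i)\ge T_i$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $j\in\Z$, the minimal number of generators of the module $(\Lambda+\varpi^{-j}L)/\varpi^{-j}L$ is $N_j=\#\{i:\mu_i>j\}$. The corresponding module for $(\bar\Lambda,\bar L)$ is a quotient of this one. The kernel is a finite submodule of $Fb/(Fb\cap\varpi^{-j}L)\cong F/O$, so it is cyclic. Thus $\#\{i:\bar\mu_i>j\}$ equals $N_j$ or $N_j-1$. Consequently $\mu_i>j$ implies $\bar\mu_i>j$, which in turn implies $\mu_{i+1}>j$.

(2) The first equality is the definition of $T_1$. For the second, complete $\varpi^{-v_L(b)}b$ to a basis of $L$, and apply \eqref{eq:wedge} with $M=\Lambda$ to the wedge product of this basis. This gives $|\mu|=\beta-v_L(b)+|\bar\mu|$.

(3) Let $\omega=\varpi^{\mu_1}e_1\wedge\dots\wedge\varpi^{\mu_{i-1}}e_{i-1}$. Since $\bar\omega\in\bigwedge^{i-1}\bar L$, formula \eqref{eq:wedge} gives
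$$
v_\Lambda(b\wedge\omega)\ge\beta+\bar\mu_1+\dots+\bar\mu_{i-1}.
$$
The coefficient of $e_1\wedge\dots\wedge e_i$ in $b\wedge\omega$ is $\pm y_i\varpi^{\mu_1+\dots+\mu_i}$, and the claim follows.
\end{proof}

Complete $u_1=\varpi^{-\beta}b$ to a basis $u_1,\dots,u_m$ of $\Lambda$. For $A\in\End(V)$ define $b'\in\bar V$ and $A'\in\End(\bar V)$ by
$$
b'=\overline{Au_1},\qquad A'\bar u_j=\overline{Au_j}\quad(j\ge2).
$$

\begin{lemma}\label{lem:rec}
If $A$ is uniform in a coset of $\Hom(\Lambda,L)$, then $(A',b')$ is uniform in a coset of $\Hom(\bar\Lambda,\bar L)\times\bar L$. The zero coset goes to the zero coset. Moreover,
$$
v_L(\kappa(A,b))=T_m+(m-1)(\mu_1+T_1)+v_{\bar L}(\kappa(A',b')).
$$
\end{lemma}

\begin{proof}
The vectors $Au_1,\dots,Au_m$ are independent and uniform in cosets of $L$, which gives the first two claims.

For every $u\in V$ we have $\overline{Au}\in A'\bar u+Fb'$. By induction on $j\ge1$, the vector $\overline{A^ju_1}$ is therefore $(A')^{j-1}b'$ plus a linear combination of $b',\dots,(A')^{j-2}b'$. Hence
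$$
\overline{Ab}\wedge\dots\wedge\overline{A^{m-1}b}=\varpi^{(m-1)\beta}\kappa(A',b').
$$
Now apply \eqref{eq:wedge} with $M=L$, together with Lemma \ref{lem:type}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
We argue by induction on $m$, for all pairs of lattices and all cosets at once. The case $m=0$ is trivial. Let $m\ge1$, and condition on $b$, which is almost surely nonzero.

Put $T_i^+=\max(T_i,0)$, and define
$$
\sigma_i=\mu_{i+1}-(T_i^+-T_{i+1}^+)\qquad(1\le i<m).
$$
Since $0\le T_i^+-T_{i+1}^+\le T_i-T_{i+1}$, Lemma \ref{lem:type}(1) gives $\mu_i\le\bar\mu_i\le\sigma_i\le\mu_{i+1}$. In particular $\sigma\prec\mu$, so $\sigma$ is nondecreasing.

Choose a basis $f_1,\dots,f_{m-1}$ adapted to $(\bar\Lambda,\bar L)$, and let $\Lambda'$ be the lattice spanned by the vectors $\varpi^{\bar\mu_i-\sigma_i}f_i$. Then $(\Lambda',\bar L)$ has type $\sigma$. Also $\Lambda'\supset\bar\Lambda$, so $\Hom(\Lambda',\bar L)\subset\Hom(\bar\Lambda,\bar L)$. By Lemma \ref{lem:rec}, the law of $(A',b')$ is thus an average of uniform measures on cosets of $\Hom(\Lambda',\bar L)\times\bar L$. Applying the induction hypothesis to each of these cosets, we obtain
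\begin{equation}\label{eq:cond}
\E\big(q^{s\,e(A,b)}\mid b\big)\le q^{sR}\,d_\sigma(z)\prod_{i=1}^{m-1}\frac1{1-z^i},
\end{equation}
where $R=T_m+(m-1)(\mu_1+T_1)+w(\sigma)-w(\mu)$.

We next bound $R$. By the definition of $\sigma$,
$$
(m-1)\mu_1+w(\sigma)-w(\mu)=-\sum_{i<m}(m-1-i)(T_i^+-T_{i+1}^+)=-\sum_{j<m}(T_1^+-T_j^+).
$$
Since $T_1\le T_1^+$ and $T_m\le T_m^+$, it follows that
\begin{equation}\label{eq:R}
R\le\sum_{i=1}^mT_i^+=mT_m^++\sum_{i<m}i(\mu_{i+1}-\sigma_i).
\end{equation}

Finally we average over $b$. The coordinates $y_1,\dots,y_m$ are independent, and each is uniform in a coset of $O$. Hence $\Prob(v(y_i)\ge j)\le q^{-j}$ for $j>0$. Let $\tau\in\Z_{\ge0}^m$. Applying Lemma \ref{lem:type}(3) to the indices with $\tau_i>0$, we get
\begin{equation}\label{eq:prob}
\Prob\big((T_1^+,\dots,T_m^+)=\tau\big)\le q^{-|\tau|}.
\end{equation}
The vector $(T_1^+,\dots,T_m^+)$ is determined by the integer $j=T_m^+\ge0$ together with $\sigma\prec\mu$. Combining \eqref{eq:cond}, \eqref{eq:R} and \eqref{eq:prob} gives
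$$
\E\,q^{s\,e(A,b)}\le\sum_{j\ge0}z^{mj}\sum_{\sigma\prec\mu}z^{\sum_{i<m}i(\mu_{i+1}-\sigma_i)}d_\sigma(z)\prod_{i=1}^{m-1}\frac1{1-z^i}.
$$
Lemma \ref{lem:branch} completes the induction.
\end{proof}

For the lower bound we need to know that the excess often vanishes.

\begin{lemma}\label{lem:generic}
If $(A,b)$ is uniform in $\Hom(\Lambda,L)\times L$, then $\Prob(e(A,b)=0)\ge\eta^{k(\mu)}$.
\end{lemma}

\begin{proof}
The case $m=0$ is trivial. Otherwise let $h$ be the multiplicity of $\mu_1$ in $\mu$. With probability $1-q^{-h}$, one of $y_1,\dots,y_h$ is a unit, and then $T_1=0$. As $T_m=v_L(b)\ge0$, all the $T_i$ vanish in this case. By Lemmas \ref{lem:type} and \ref{lem:rec}, we then have $\bar\mu=(\mu_2,\dots,\mu_m)$ and $e(A,b)=e(A',b')$, with $(A',b')$ uniform in $\Hom(\bar\Lambda,\bar L)\times\bar L$. Iterating, each distinct entry of $\mu$, of multiplicity $h$, contributes a factor $\prod_{i\le h}(1-q^{-i})\ge\eta$.
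\end{proof}

\section{Proofs of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We use the notation of \S\ref{sec:red}. By Lemma \ref{lem:row} and Theorem \ref{thm:moment}, the measure $p_*\nu$ is the average over $(A,b)$ of uniform probability measures on sets of volume $q^{-e(A,b)}\vol(\fc_\lambda)>0$. In particular it has a density.

(1) The case $r=1$ holds because $C(\lambda,1)\ge1$. Let $r>1$, $s=1-\frac1r$ and $z=q^{-1/r}$. The uniform probability density on a set of volume $\delta$ has $L^r$ norm $\delta^{-s}$. Minkowski's inequality and Theorem \ref{thm:moment} give
$$
\|p_*\nu\|_r\le\vol(\fc_\lambda)^{-s}\,\E\,q^{s\,e(A,b)}\le\vol(\fc_\lambda)^{-s}\,d_\mu(z)P(z).
$$
When Lemma \ref{lem:branch} is applied to $\lambda$, the term $\sigma=\mu$ equals $d_\mu(z)$. Hence $d_\mu(z)\le d_\lambda(z)$.

(2) Write $z=q^{-1/r}=e^{-\theta}$, so that $\theta=(\log q)/r$. Then
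$$
\log P(z)=\sum_{j\ge1}\frac1{j(e^{j\theta}-1)}\le\frac{\pi^2}{6\theta}.
$$
In $d_\lambda(z)$, a factor with $\lambda_i=\lambda_j$ equals $1$, and any other factor is at most $(1-z^{j-i})^{-1}$. For each $h\ge1$, at most $(k(\lambda)-1)h$ pairs with $j-i=h$ have $\lambda_i\ne\lambda_j$. The claim now follows from
$$
-\sum_{h\ge1}h\log(1-z^h)=\sum_{j\ge1}\frac1{4j\sinh^2(j\theta/2)}\le\frac{\zeta(3)}{\theta^2}.
$$

(3) If $A_0=0$, the coset in Lemma \ref{lem:row} lies in $\fc_\lambda$. When $e(A,b)=0$ it has the same volume as $\fc_\lambda$, so it equals $\fc_\lambda$. By Lemma \ref{lem:generic} this happens with probability at least $\eta^{k(\mu)}\ge\eta^{k(\lambda)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
For (1), write $\phi$ as a linear combination of characteristic functions of disjoint cosets of $\varpi^m\gl_n(O)$, and apply Theorem \ref{thm:A} with $\lambda=(m,\dots,m)$.

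For (2), it suffices in the same way to treat a single coset $gK_m$ with $g=k_1\varpi^\lambda k_2$ and $k_1,k_2\in K$. On this coset $|\det|$ is constant, so $dg$ is proportional to the additive Haar measure. Put $\lambda'=\lambda+(m,\dots,m)$. Then $C(\lambda',r)=C(\lambda,r)$ and $\vol(\fc_{\lambda'})=q^{-mn(n+1)/2}\vol(\fc_\lambda)$.

If $m\ge1$, then $k_1^{-1}(gK_m)k_1$ is a coset of $\g_{\lambda'}$. If $m=0$, it is a subset of $\g_\lambda$ of relative measure at least $\eta>\frac14$. Since $p$ is invariant under conjugation, Theorem \ref{thm:A}(1) gives the claim in both cases.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
The lower bound is Theorem \ref{thm:A}(3). Put $\alpha=\pi^2/(6\log q)$ and $N=\log(1/\delta)$. By Theorem \ref{thm:A} and H\"older's inequality,
$$
\Prob(p(A)\in S)\le\delta\,e^{\alpha r+N/r}\qquad(r\ge1).
$$
If $N\ge\alpha$, take $r=\sqrt{N/\alpha}$. This gives the bound $\delta e^{2\sqrt{\alpha N}}$, which is the one claimed. If $N<\alpha$, that bound is at least $1$.
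\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
The source and target are affine spaces, so by miracle flatness it suffices to show that every fiber has dimension at most $(n^2-n)m$. The set of points of $\mathbb A^{nm}_{\Z}$ where this fails is constructible. If it is nonempty, it contains a closed point. We may therefore consider only a fiber $Y$ over a point with finite residue field.

Let $\F_q$ be a finite extension of that field, and take $F=\F_q((t))$. The number $q^{-n^2m}|Y(\F_q)|$ is the probability that $p$ maps a uniform element of $\g_\lambda$ into a given coset of $t^m\fc_\lambda$. By Theorem \ref{thm:A} and H\"older's inequality,
$$
|Y(\F_q)|\le C(\lambda,r)\,q^{\,n^2m-nm(1-1/r)},
$$
and $C(\lambda,r)$ stays bounded as $q\to\infty$. By the Lang--Weil estimates, a nonempty $Y$ has at least $\frac12q^{\dim Y}$ points for infinitely many $q$. Hence $\dim Y\le(n^2-n)m+nm/r$. Taking $r>nm$ finishes the proof.
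\end{proof}

\section{The dependence on $r$}\label{sec:sharp}

Let $\rho_n$ be the density of the push forward of the uniform probability measure on $\gl_n(O)$. By Theorem \ref{thm:A}, $\sup_n\|\rho_n\|_r$ grows at most exponentially in $r$. We show that exponential growth does occur, and that there is no uniform bound for $r=\infty$.

\begin{proposition}\label{prop:sharp}
We have $\rho_n\ge\eta\,e^{n/q}$ on a set of measure at least $q^{-n^2}$. Consequently, for $r\ge2q\log q$,
$$
\sup_n\|\rho_n\|_r\ge\eta\,\exp\Big(\frac1{2q}\Big\lfloor\frac r{2q\log q}\Big\rfloor\Big).
$$
\end{proposition}

\begin{proof}
Let $\Sigma\subset O^n$ be the set of monic polynomials with $n$ distinct roots in $O$. We recall the standard computation of $\rho_n$ on $\Sigma$. Put $\Delta(a)=\prod_{i<j}(a_i-a_j)$.

Consider the pairs consisting of a full flag in $F^n$ and an integral matrix preserving it. Those whose flag has a given reduction modulo $\varpi$ are parametrized by pairs $(u,B)$, where $u\in K_1$ is lower unipotent and $B\in\gl_n(O)$ is upper triangular. The matrix is then $kuBu^{-1}k^{-1}$, for a fixed $k\in K$. The total measure of these charts is
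$$
\gamma_n=q^{-n(n-1)/2}\prod_{i=1}^n\frac{q^i-1}{q-1}=\prod_{i=1}^n\frac{1-q^{-i}}{1-q^{-1}}\ge\eta\,e^{n/q}.
$$
The map $(u,B)\mapsto kuBu^{-1}k^{-1}$ has Jacobian of absolute value $|\Delta(a)|$, where $a$ is the diagonal of $B$. A matrix in $p^{-1}(\Sigma)$ preserves exactly $n!$ flags. The map $a\mapsto\prod_i(\bfx-a_i)$ also has Jacobian $\pm\Delta(a)$, and is $n!$-to-one over $\Sigma$. Comparing the two changes of variables gives $\rho_n=\gamma_n$ almost everywhere on $\Sigma$.

For uniform $a\in O^n$ and $i\ne j$ we have $\E\,v(a_i-a_j)=1/(q-1)\le1$. Jensen's inequality and the bound $n!\le q^{n(n-1)/2}$ then give
$$
\vol(\Sigma)=\frac1{n!}\,\E|\Delta(a)|\ge\frac{q^{-n(n-1)/2}}{n!}\ge q^{-n^2}.
$$
Thus $\|\rho_n\|_r\ge\eta\exp\big(\frac nq-\frac{n^2\log q}r\big)$. Take $n=\lfloor r/(2q\log q)\rfloor$.
\end{proof}

\begin{thebibliography}{AAGKS}

\bibitem[AAGKS]{AAGKS} A. Aizenbud, N. Avni, D. Gourevitch, D. Kazhdan, E. Sayag, \emph{A proof of Harish-Chandra's integrability theorem for cuspidal representations of $\GL_n(\F_\ell((t)))$}, arXiv:2606.14279.

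\bibitem[AGKS1]{AGKS1} A. Aizenbud, D. Gourevitch, D. Kazhdan, E. Sayag, \emph{The jet schemes of the nilpotent cone of $\gl_n$ over $\F_\ell$ and analytic properties of the Chevalley map}, arXiv:2602.16384.

\bibitem[AGKS2]{AGKS2} A. Aizenbud, D. Gourevitch, D. Kazhdan, E. Sayag, with I. Glazer and Y. Hendel, \emph{On Harish-Chandra's integrability theorem in positive characteristic}, arXiv:2602.16389.

\bibitem[BKV]{BKV} A. Bouthier, D. Kazhdan, Y. Varshavsky, \emph{Perverse sheaves on infinite-dimensional stacks, and affine Springer theory}, Adv. Math. 408 (2022).

\bibitem[DE]{DE} I. Dumitriu, A. Edelman, \emph{Matrix models for beta ensembles}, J. Math. Phys. 43 (2002).

\bibitem[HC]{HC} Harish-Chandra, \emph{Harmonic analysis on reductive $p$-adic groups}, notes by G. van Dijk, Lecture Notes in Math. 162, Springer, 1970.

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

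\bibitem[Mus]{Mus} M. Musta\c t\u a, \emph{Jet schemes of locally complete intersection canonical singularities}, with an appendix by D. Eisenbud and E. Frenkel, Invent. Math. 145 (2001).

\bibitem[ST]{ST} S. W. Shin, N. Templier, \emph{Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions}, with appendices by R. Kottwitz and by R. Cluckers, J. Gordon, I. Halupczok, Invent. Math. 203 (2016).

\bibitem[Tsa]{Tsa} C.-C. Tsai, \emph{On local integrability results for $p$-adic reductive groups}, arXiv:2604.15079.

\bibitem[VP]{VP} R. Van Peski, \emph{Limits and fluctuations of $p$-adic random matrix products}, Selecta Math. 27 (2021).

\bibitem[Yun]{Yun} Z. Yun, \emph{Orbital integrals and Dedekind zeta functions}, in \emph{The legacy of Srinivasa Ramanujan}, Ramanujan Math. Soc. Lect. Notes Ser. 20, 2013.

\end{thebibliography}
\end{document}
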